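\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}

\def\CC{{\mathbb{C}}}
\def\DD{{\mathbb{D}}}
\def\LL{{\mathbb{L}}}
\def\PP{{\mathbb{P}}}
\def\QQ{{\mathbb{Q}}}
\def\ZZ{{\mathbb{Z}}}
\def\Ac{{\mathcal{A}}}
\def\Dc{{\mathcal{D}}}
\def\Fc{{\mathcal{F}}}
\def\Gc{{\mathcal{G}}}
\def\Hc{{\mathcal{H}}}
\def\Kc{{\mathcal{K}}}
\def\Mc{{\mathcal{M}}}
\def\Oc{{\mathcal{O}}}
\def\Vc{{\mathcal{V}}}
\def\Wc{{\mathcal{W}}}
\def\lct{{\mathrm{lct}}}
\def\spe{{\mathrm{sp}}}
\def\pr{{\mathrm{pr}}}
\def\Disc{{\mathrm{Disc}}}
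\def\dd{{\mathrm{d}}}

\begin{document}

\title[The Shafarevich conjecture for hypersurfaces in a fixed variety]{The Shafarevich conjecture for hypersurfaces of large degree in varieties of positive genus and in weakly exceptional Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hypersurfaces with good reduction in a linear system on a smooth projective variety $V$ over a number field are the integral points of the complement of a discriminant. We prove that there are finitely many of them in two situations. In the first one, $V$ is any variety of positive geometric genus and the linear system is $|dH|$, with $H$ ample and $d$ large. In the second one, $V$ is a Fano variety with $\alpha$-invariant at least $1$, for instance a general hypersurface of degree $n+1\geq 6$ in $\PP^{n+1}$, and the linear system is $|-dK_V|$ for any $d\geq 2$. The proof combines the Hodge theory of cyclic covers with the Subspace Theorem.
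\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $V$ be a smooth, projective and geometrically connected variety of dimension $n\geq 1$ over a number field $k$, and let $L$ be an ample line bundle on $V$. The singular members of the linear system $|L|$ form a closed subset $\Delta\subset |L|$, the \emph{discriminant}. It is the dual variety of $V$ when $L$ is very ample. Choose a finite set $S$ of places of $k$, containing the archimedean ones, and a projective model of $V$ over the ring $\Oc_{k,S}$ of $S$-integers. A hypersurface $X\in|L|$ defined over $k$ has \emph{good reduction outside $S$} if its closure in this model is smooth over $\Oc_{k,S}$. When $S$ is large enough, these hypersurfaces are the $S$-integral points of $|L|\setminus\Delta$. The \emph{Shafarevich conjecture for hypersurfaces in $V$} predicts that, for $L$ positive enough, they are finite in number up to the automorphisms of $(V,L)$. It is modelled on Faltings' theorem for curves \cite{Fal83}. We refer to \cite{JL17,KM23} for statements of this type and their relation to the Lang--Vojta conjecture.

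Few ambient varieties have been treated in dimension $n\geq 3$. Lawrence and Sawin \cite{LS} proved the conjecture for abelian varieties, under a numerical condition when $n=3$. Their method has been carried over to tori \cite{Ji24} and to higher codimension in abelian varieties \cite{KM23,Lu25}. It relies on an infinite supply of characters of the fundamental group of $V$. In $\PP^n$, finiteness is known in special cases such as those of Hodge level at most one \cite{JL17}. For general degrees the available results give non-density \cite{LV20} or sparsity \cite{ELV23}. Complements of duals of curves are studied in \cite{CGMP26}. We know of no published finiteness theorem for complete linear systems of large degree on a simply connected variety of dimension at least $3$.

\medskip

In this paper we prove finiteness in the following two cases (Corollaries \ref{cor:genus} and \ref{cor:fano}).
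\begin{itemize}
\item[-] $V$ is \emph{any} variety with $H^0(V,K_V)\neq 0$, and $L=dH$ with $H$ ample and $d$ large. No assumption is made on the base locus of $|K_V|$, on the Kodaira dimension or on the fundamental group.
\item[-] $V$ is a Fano variety which is \emph{weakly exceptional}, i.e.~has $\alpha$-invariant at least $1$, and $L=-dK_V$ with $d\geq 2$. Such a variety is rationally connected and carries no nonzero holomorphic form of positive degree.
\end{itemize}
In both cases there is no need to divide by automorphisms. The two statements are instances of Theorem \ref{thm:main}, whose only hypothesis is that $K_V+jH$ has a nonzero section for some integer $j$ between $0$ and the $\alpha$-invariant of $(V,H)$. This hypothesis fails for $\PP^n$, and we do not settle that case. For an arbitrary $V$ we obtain finiteness in large linear subsystems (Corollary \ref{cor:subsystem}).

Our strategy is that of the proof of Siegel's theorem by Corvaja and Zannier \cite{CZ02}: one passes to an \'etale cover on which the boundary has many components, and then applies the Subspace Theorem. In higher dimension, this idea appears in \cite{Fal02,Zan05,Lev09,AM22}. As in \cite{ELV23}, our covers come from monodromy with finite coefficients, and as in \cite{CT99} we use the monodromy of cyclic covers branched along $X$. The difficulty is to show that these covers split \emph{every} boundary divisor of \emph{every} subvariety of $|L|\setminus\Delta$. Nothing is known a priori about the monodromy group of such a subvariety, and the hypersurfaces on its boundary may be non-reduced. We show that if a boundary divisor does not split, then certain adjoint forms lie in the Tjurina ideal of the corresponding singular hypersurfaces. A count of multiplicities then gives a contradiction.

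\medskip

Section \ref{sec:prelim} collects the facts from Hodge theory and Diophantine approximation that we use. In Section \ref{sec:monodromy} we study the monodromy along the discriminant and construct the covers (Proposition \ref{prop:split}). The finiteness theorems and some examples are given in Section \ref{sec:finiteness}.

\section{Notation and background material}\label{sec:prelim}

We fix an ample line bundle $H$ on $V$ and an integer $d\geq 2$, and we set $L=dH$. We also fix an embedding $k\subset\CC$. Geometric statements refer to the complex varieties. The log canonical threshold of an effective divisor $X$ on $V$ is denoted by $\lct(X)$. If $X$ has multiplicity at most $\nu$ at every point, then $\lct(X)\geq 1/\nu$ \cite[\S 9.5]{Laz04}. The $\alpha$-invariant is
$$\alpha(V,H)=\inf\{\, m\cdot\lct(X) \ : \ m\geq 1,\ X\in|mH| \,\}.$$

\subsection{Cyclic covers}\label{subsec:cyclic}
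Let $Y$ be a smooth variety of pure dimension $n$, and let $\overline Y$ be a smooth compactification whose boundary $E$ has normal crossings. By \cite{Del71} and Poincar\'e duality, the complexes $\Omega^\bullet_{\overline Y}(\log E)(-E)$ and $\Omega^\bullet_{\overline Y}(\log E)$ compute $H^n_c(Y,\CC)$ and $H^n(Y,\CC)$ with their Hodge filtrations, and
\begin{equation}\label{eq:topF}
F^nH^n_c(Y,\CC)=H^0(\overline Y,\Omega^n_{\overline Y}), \qquad F^nH^n(Y,\CC)=H^0(\overline Y,\Omega^n_{\overline Y}(\log E)).
\end{equation}
In particular, the natural map $\rho:H^n_c(Y)\to H^n(Y)$ is injective on $F^n$. The part of weight $n$ in $H^n(Y)$ is the image of $H^n(\overline Y)$. Hence a logarithmic $n$-form whose class has weight $n$ is holomorphic on $\overline Y$.

Set $B=H^0(V,L)\setminus\{0\}$. For $f\in B$, let $X_f$ be the divisor of $f$ and let
$$Y_f=\{(x,y) \ : \ x\in V\setminus X_f,\ y\in H_x,\ y^d=f(x)\}.$$
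This is an \'etale $\mu_d$-cover of $V\setminus X_f$, possibly disconnected. The $Y_f$ are the fibers of a smooth morphism $p$ onto $B$. The constructible sheaf $\Fc=R^np_!\QQ$ has stalks $H^n_c(Y_f,\QQ)$. It is a local system on the open subset $B^\circ$ where $X_f$ is smooth.

Let $0\leq j<d$. A section $\omega\in H^0(V,K_V+jH)$ gives an $n$-form $\omega/y^j$ on $Y_f$. We use the subscript $(j)$ for the eigenspace on which $\mu_d$ acts as it does on $y^{-j}$. If $f\in B^\circ$, then $Y_f$ is the complement of the ramification divisor in the smooth cyclic cover $\overline Y_f$ of $V$. In this case \eqref{eq:topF} gives an isomorphism
\begin{equation}\label{eq:smoothF}
H^0(V,K_V+jH)\xrightarrow{\ \sim\ } F^nH^n_c(Y_f,\CC)_{(j)}, \qquad \omega\mapsto[\omega]_f:=[\omega/y^j],
\end{equation}
which depends holomorphically on $f$. Since $\mu_d$ acts trivially on the ramification divisor, the non-invariant part of $H^n_c(Y_f,\QQ)$ is that of $H^n(\overline Y_f,\QQ)$. It is therefore pure of weight $n$.

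Now let $f\in B$ be arbitrary and suppose that $j/d\leq\lct(X_f)$. Then $\omega/y^j$ is a logarithmic form on $Y_f$. Indeed, on a log resolution of $X_f$ the $d$-canonical form $\omega^d/f^j$ has poles of order at most $d$. So it is a logarithmic $d$-canonical form on $V\setminus X_f$, and the same holds for its pullback $(\omega/y^j)^d$ on $Y_f$.

\subsection{Degenerations}\label{subsec:limit}
Let $t\mapsto f_t$ be a holomorphic map from a disc $\DD$ to $B$ which sends $\DD^*=\DD\setminus\{0\}$ into $B^\circ$. We write $X_t$, $Y_t$ and $[\omega]_t$ for the objects attached to $f_t$. Choose a relatively compact open subset $U$ of the affine variety $V\setminus X_0$ whose inclusion is a homotopy equivalence, and let $\widetilde U\subset Y_0$ be its preimage. Then $\widetilde U$ and $Y_0$ have the same cohomology, with or without compact supports. After shrinking $\DD$, we have $|f_t/f_0-1|<1$ on $U$, and we get open embeddings
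$$\iota_t:\widetilde U\to Y_t,\qquad (x,y)\mapsto \big(x,(f_t/f_0)^{1/d}(x)\,y\big).$$
Extension by zero and restriction along $\iota_t$ define $\mu_d$-equivariant maps
$$H^n_c(Y_0)\xrightarrow{\ \spe_t\ }H^n_c(Y_t)\xrightarrow{\ r_t\ }H^n(Y_0).$$
The first one is the specialization map of the sheaf $\Fc$. By construction,
\begin{equation}\label{eq:r}
r_t\circ\spe_t=\rho,\qquad \int_{Y_0}r_t(a)\cup b=\int_{Y_t}a\cup\spe_t(b),\qquad \lim_{t\to 0}r_t([\omega]_t)=[\omega/y^j]\in H^n(Y_0,\CC).
\end{equation}

Suppose now that $\DD$ is a neighborhood of a point $0$ of a smooth connected algebraic curve $C$, and that $f:C\to B$ is a morphism sending $C^*=C\setminus\{0\}$ into $B^\circ$. Let $\Hc$ be the pullback of $\Fc$ to $C^*$, and let $H_\infty$ be the space of its multivalued sections over $\DD^*$. The maps $\spe_t$ define a map $\spe:H^n_c(Y_0,\QQ)\to H_\infty$. We set
$$W=\mathrm{im}(\spe)\subset H_\infty.$$
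The local monodromy at $0$ acts trivially on $W$. After a finite base change it is unipotent on $H_\infty$, and the following standard facts apply.
\begin{itemize}
\item[(H1)] $\Hc$ is an admissible variation of mixed Hodge structure. Admissible variations with unipotent monodromy at $0$ form an abelian tensor category, on which the limit mixed Hodge structure is an exact tensor functor. If the monodromy at $0$ is trivial, the variation extends across $0$, and the limit is its fiber at $0$ \cite{SZ85,Kas86,FF14}.
\item[(H2)] The map $\spe$ is a morphism of mixed Hodge structures. This is the natural morphism from the special fiber to the nearby cycles, combined with base change for $p_!$, in the theory of mixed Hodge modules \cite{Sai90}.
\item[(H3)] The global flat sections of an admissible variation on $C^*$ form a constant subvariation \cite[Proposition 4.19]{SZ85}.
\end{itemize}

\subsection{Integral points}\label{subsec:RV}
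We use absolute logarithmic heights $h$ and proximity functions $m_S$, so that they are compatible with extensions of $k$. If $D$ is an effective divisor on a projective variety, then $h_D=m_S(\cdot,D)+O(1)$ on any set of $(D,S)$-integral points. By the Chevalley--Weil theorem, these points lift to any given finite \'etale cover of the complement of $D$ over a single number field.

For an ample divisor $\Ac$ and a nonzero effective Cartier divisor $E$, set
$$\beta(\Ac,E)=\liminf_{N\to\infty}\frac{\sum_{s\geq 1}h^0(N\Ac-sE)}{N\,h^0(N\Ac)}.$$
We use the Subspace Theorem in the form given by Ru and Vojta \cite[General Theorem]{RV20}, which builds on \cite{Aut11}. Let $E_1,\ldots,E_l$ be nonzero effective Cartier divisors on a projective variety over $k$. Assume that they \emph{intersect properly}: at each point, the local equations of those which contain the point form a regular sequence. Then for every $\varepsilon>0$ the inequality
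\begin{equation}\label{eq:RV}
m_S(P,E_1+\cdots+E_l)\leq\Big(\max_i\beta(\Ac,E_i)^{-1}+\varepsilon\Big)h_{\Ac}(P)
\end{equation}
holds for all $k$-points $P$ outside a proper Zariski closed subset.

\section{Monodromy along the discriminant}\label{sec:monodromy}

In this section we work over $\CC$. The \emph{Tjurina ideal} of $X_f$ at a point $x\in X_f$ is the ideal of $\Oc_{V,x}$ generated by a local equation of $X_f$ and its partial derivatives.

\begin{defn}\label{def:witness}
A \emph{witness} for a singular hypersurface $X\in|L|$ is a section $\omega\in H^0(V,K_V+jH)$, with $0\leq j<d$, such that
\begin{itemize}
\item[(i)] $j/d\leq\lct(X)$, and
\item[(ii)] at some point of $X$, the germ of $\omega$ does not lie in the Tjurina ideal of $X$.
\end{itemize}
\end{defn}

We will prove that a witness for $X_0$ forces the subspace $W$ to have an infinite orbit under the global monodromy. Condition (ii) enters through the following local statement. The complex used in its proof is dual to the pole order complex of \cite{DD90}, and the freeness argument is a global counterpart of the freeness of the Brieskorn lattice of an isolated singularity. Here the singularities of $X_0$ are arbitrary.

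\begin{lem}\label{lem:tjurina}
Let $f_t$ be a family over $\DD$ as in \S\ref{subsec:limit}, and let $\omega\in H^0(V,K_V+jH)$ with $0\leq j<d$. Assume that there are classes $e_1,\ldots,e_l\in H^n_c(Y_0,\CC)_{(j)}$ and holomorphic functions $a_1,\ldots,a_l$ on $\DD$ such that
$$[\omega]_t=\sum_i a_i(t)\,\spe_t(e_i)\qquad\text{for all } t\neq 0.$$
Then $\omega$ lies in the Tjurina ideal of $X_0$ at every point of $X_0$.
\end{lem}

\begin{proof}
Set $c=j/d$, and let $I$ be the ideal sheaf on $V\times\DD$ generated by $f(x,t)=f_t(x)$. Outside the zeros of $f$, the bundle $H^{\otimes j}$ has a relative connection given in a local frame of $H$ by
$$\nabla=\dd-c\,\dd f/f,$$
where $\dd$ is the differential along $V$. The branches of $y^j=f^c$ span a local system $\LL\subset H^{\otimes j}$ of flat sections. Division by $y^j$ identifies $H^n_c(V\setminus X_t,\LL_t)$ with $H^n_c(Y_t,\CC)_{(j)}$. Consider the complex of analytic sheaves $(\Kc^\bullet,\nabla)$ on $V\times\DD$ with terms
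$$\Kc^q=I^{\,n-q}\,\Omega^q_{V\times\DD/\DD}\otimes H^{\otimes j},\qquad 0\leq q\leq n.$$
Its differential is $\Oc_\DD$-linear. Its restriction $\Kc_t^\bullet$ to $V\times\{t\}$ is the analogous complex for $f_t$.

The sheaf $\Kc^q$ is isomorphic to the pullback of $\Omega^q_V\otimes H^{\otimes(j-(n-q)d)}$. Hence $\Mc=R^n\pr_{\DD*}\Kc^\bullet$ is a coherent sheaf on $\DD$. For $q<n$ the exponent $j-(n-q)d$ is negative. By the Kodaira--Akizuki--Nakano vanishing theorem, $H^b(V,\Kc^q_s)=0$ whenever $b+q<n$, and so $\mathbb H^{n-1}(V,\Kc^\bullet_s)=0$ for every $s\in\DD$, including $s=0$. Multiplication by $t-s$ therefore gives an exact sequence
$$0\longrightarrow\Mc_s\xrightarrow{\ t-s\ }\Mc_s\longrightarrow\mathbb H^n(V,\Kc^\bullet_s),$$
where $\Mc_s$ is the stalk. Thus $\Mc$ is locally free, and its fiber at $s$ injects into $\mathbb H^n(V,\Kc^\bullet_s)$.

We claim that for $t\neq 0$ the complex $\Kc_t^\bullet$ is a resolution of the extension by zero of $\LL_t$. Outside $X_t$ this is the Poincar\'e lemma. At a point of $X_t$, choose coordinates with $f_t=z_1$, and let $\kappa$ be the contraction with $z_1\partial/\partial z_1$. It maps $\Kc_t^q$ into $\Kc_t^{q-1}$. The operator $\nabla\kappa+\kappa\nabla$ multiplies the monomial form $z^a\dd z_J$ by $a_1+1-c$ if $1\in J$, and by $a_1-c$ otherwise. In the second case $q<n$, so that $a_1\geq 1$. All these numbers are at least $1-c>0$. So the operator is invertible on the stalk, which is therefore acyclic. This proves the claim. Moreover, $\Kc_t^\bullet$ is a subcomplex of $\Omega_V^\bullet(\log X_t)(-X_t)\otimes H^{\otimes j}$, with the same term in degree $n$. The latter complex is the $(j)$-part of the one which computes $H^n_c(Y_t,\CC)$ in \S\ref{subsec:cyclic}. It follows that
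$$\mathbb H^n(V,\Kc_t^\bullet)=H^n_c(Y_t,\CC)_{(j)}\qquad(t\neq 0),$$
and that the class of $\omega\in H^0(V,\Kc_t^n)$ in this group is $[\omega]_t$.

Let $u$ be the inclusion of $U\times\DD$ in $V\times\DD$. On $U\times\DD$, multiplication by $(f_t/f_0)^c$ identifies the pullback of $\LL_0$ with $\LL$. Hence $R^n\pr_{\DD*}(u_!\LL)$ is the constant sheaf with stalk $H^n_c(Y_0,\CC)_{(j)}$. The inclusion $u_!\LL\to\Kc^\bullet$ sends $e_i$ to a section $\epsilon_i$ of $\Mc$, whose value at $t\neq 0$ is $\spe_t(e_i)$. The form $\omega$ also defines a section $[\omega]$ of $\Mc$. By assumption, $[\omega]-\sum a_i\epsilon_i$ vanishes in the fibers over $\DD^*$. As $\Mc$ is locally free, this section is zero.

Taking $t=0$, we find that the class of $\omega$ in $\mathbb H^n(V,\Kc^\bullet_0)$ comes from the cohomology of $u_!\LL_0$. This sheaf has zero stalk at any point $x\in X_0$, so the germ of $\omega$ at $x$ is exact in $\Kc_0^\bullet$. In other words, there is a germ $\eta$ of holomorphic $(n-1)$-form such that
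$$\omega=\nabla(f_0\eta)=(1-c)\,\dd f_0\wedge\eta+f_0\,\dd\eta.$$
The right-hand side lies in the Tjurina ideal.
\end{proof}

The next result is global: it uses that $C$ is an algebraic curve.

\begin{prop}\label{prop:orbit}
Let $f:C\to B$ be as in \S\ref{subsec:limit}. If $X_0$ is singular and has a witness, then the orbit of the subspace $W$ under $\pi_1(C^*)$ is infinite.
\end{prop}

\begin{proof}
Let $\omega\in H^0(V,K_V+jH)$ be a witness, and suppose that the orbit is finite. We may replace $C$ by a finite cover, from which we remove all the points above $0$ but one. So we may assume that the monodromy at $0$ is unipotent and that $W$ comes from a local subsystem $\Wc\subset\Hc$, of rank $s$ say. Since $\Hc$ has an integral structure, the monodromy acts on $\bigwedge^sW$ by $\pm1$. We may thus also assume that $\bigwedge^s\Wc$ is generated by a global flat section $w$.

We first show that $\Wc$ is a subvariation. By (H2), $W$ is a mixed Hodge substructure of $H_\infty$, so $\QQ w$ is one of $\bigwedge^sH_\infty$. By (H3), the inclusion of $H^0(C^*,\bigwedge^s\Hc)$ in $\bigwedge^sH_\infty$ is a morphism of mixed Hodge structures, and hence $w$ spans a constant subvariation of $\bigwedge^s\Hc$. Up to a Tate twist, the exterior product with $w$ is then a morphism of admissible variations $\Hc\to\bigwedge^{s+1}\Hc$. Its kernel is $\Wc$. By (H1), $\Wc$ is an admissible variation. It extends across $0$, and its fiber at $0$ is the mixed Hodge structure
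$$W\simeq H^n_c(Y_0,\QQ)/\ker(\spe).$$
In particular the non-invariant part of $W$ is pure of weight $n$, because that of $\Hc$ is.

Next we show that for every $\gamma\in H^0(V,K_V+jH)$, the form $\gamma/y^j$ extends holomorphically to a smooth compactification of $Y_0$. If $j=0$, this form is pulled back from $V$ and there is nothing to prove. Let $j>0$. By \eqref{eq:r}, the image of $r_t$ is orthogonal to $\ker(\spe)$. Passing to the limit, so is the class of $\gamma/y^j$ in $H^n(Y_0,\CC)$. By Poincar\'e duality, $\ker(\spe)^\perp$ is a mixed Hodge substructure of $H^n(Y_0,\QQ)$, equivariantly isomorphic to $W^\vee(-n)$. So its non-invariant part is pure of weight $n$, and the class of $\gamma/y^j$ has weight $n$. This form is logarithmic by condition (i), hence it is holomorphic by \S\ref{subsec:cyclic}.

It follows from \eqref{eq:topF} that $F^nH^n_c(Y_0,\CC)_{(j)}$ has dimension at least $h=h^0(V,K_V+jH)$. By \eqref{eq:r}, the maps $r_t$ restrict on $W$ to a single linear map $r:W\to H^n(Y_0)$, and $r\circ\spe=\rho$. Now $\rho$ is injective on $F^n$, and $\spe$ is strict for the Hodge filtration. Therefore $\spe$ maps $F^nH^n_c(Y_0,\CC)$ isomorphically onto $F^nW$, and $r$ is injective on $F^nW$.

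The Hodge bundle $F^n\Wc_{(j)}$ is a subbundle of $W\otimes\Oc_\DD$ with fiber $F^nW_{(j)}$ at $0$. So its rank is at least $h$. Over $\DD^*$ it is contained in $F^n\Hc_{(j)}$, which has rank $h$ by \eqref{eq:smoothF}. The two bundles are thus equal over $\DD^*$, and $t\mapsto[\omega]_t$ is a holomorphic section of $F^n\Wc_{(j)}$ there.

Fix norms on $W\otimes\CC$ and $H^n(Y_0,\CC)$. Since $r$ is injective on the fiber at $0$, there is a constant $M$ such that $\|v\|\leq M\|r(v)\|$ for all $v$ in the nearby fibers of $F^n\Wc$. By \eqref{eq:r}, $r([\omega]_t)$ is bounded as $t\to0$, so $[\omega]_t$ is bounded too. It therefore extends to a holomorphic map $\DD\to(W\otimes\CC)_{(j)}$. Lemma \ref{lem:tjurina} now applies, and its conclusion contradicts condition (ii).
\end{proof}

We turn this into a statement on finite covers. Let $\overline Z$ be a smooth connected projective variety, let $D=\sum D_i$ be a simple normal crossing divisor, and set $Z=\overline Z\setminus D$. We say that $D$ \emph{splits indefinitely} if for every integer $q$ there is a connected finite \'etale Galois cover $Z'\to Z$ with the following property: if $\pi:\overline Z{}'\to\overline Z$ is the normalization of $\overline Z$ in $Z'$, then each $\pi^{-1}(D_i)$ has at least $q$ irreducible components.

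\begin{prop}\label{prop:split}
Let $g:\overline Z\to|L|$ be a morphism such that $g^{-1}(\Delta)=D$ as sets. If every hypersurface in $g(D)$ has a witness, then $D$ splits indefinitely.
\end{prop}

\begin{proof}
For $f\in B^\circ$, let $\Lambda_f$ be the quotient of $H^n_c(Y_f,\ZZ)$ by its torsion. Let $\Gc_f$ be the set of $\mu_d$-stable subspaces of $\Lambda_f\otimes\QQ$. For $\ell\geq 1$, let $\Gc_{\ell,f}$ be the finite set of $\mu_d$-stable subgroups of $\Lambda_f/\ell\Lambda_f$. The isomorphism $Y_f\simeq Y_{\lambda f}$ given by $y\mapsto\lambda^{1/d}y$ is well defined up to $\mu_d$. So these discrete sets are the fibers of covering spaces $\Gc$ and $\Gc_\ell$ of $|L|\setminus\Delta$, which we pull back to $Z$. Intersecting with $\Lambda_f$ and reducing modulo $\ell$ gives a map $\Gc\to\Gc_\ell$. It is injective on any given finite subset of $\Gc_f$ when $\ell$ is large. Indeed, a lattice vector outside a saturated sublattice remains outside it modulo every large $\ell$.

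Fix $i$. Choose a Zariski open subset $O\subset\overline Z$ such that $D^\circ=O\cap D$ is a nonempty subset of $D_i$, the map $g$ lifts to $f:O\to B$, and $f^*\Fc$ is locally constant on $D^\circ$. Let $T\subset O$ be a tubular neighborhood of $D^\circ$, and let $v$ be the inclusion of $T^*=T\setminus D^\circ$ in $T$. The specialization map
$$f^*\Fc|_{D^\circ}\longrightarrow(v_*v^*f^*\Fc)|_{D^\circ}$$
is a morphism of local systems on $D^\circ$. Its target consists of the invariants of the loop around $D^\circ$. So its image defines a $\mu_d$-stable local subsystem of $f^*\Fc$ on $T^*$, that is, a section of $\Gc$ over $T^*$.

Take a smooth connected locally closed curve $C\subset O$ which meets $D^\circ$ at exactly one point $0$, and a base point $z\in C^*$ close to $0$. The value of our section at $z$ is the subspace $W$ attached to $f|_C$. Let $\Gamma=\pi_1(Z,z)$, and let $\Gamma_i\subset\Gamma$ be the image of $\pi_1(T^*,z)$. Then $\Gamma_i$ fixes $W$, whereas the $\Gamma$-orbit of $W$ is infinite by Proposition \ref{prop:orbit}. For $\ell$ large, the image of this orbit in $\Gc_\ell$ has at least $q$ elements. The kernel $N_i$ of the action of $\Gamma$ on the fiber of $\Gc_\ell$ is then a normal subgroup of finite index, with $[\Gamma:N_i\Gamma_i]\geq q$.

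Let $Z'\to Z$ be the Galois cover defined by $\bigcap_iN_i$. For $i$ and $T$ as above, $\pi^{-1}(T^*)$ has at least $q$ connected components. Since $\overline Z{}'$ is normal, the same holds for $\pi^{-1}(T)$, and each component maps onto $T$. So $\pi^{-1}(D^\circ)$ has at least $q$ connected components, and $\pi^{-1}(D_i)$ has at least $q$ irreducible components.
\end{proof}

\section{Hypersurfaces with good reduction}\label{sec:finiteness}

In this section we return to the number field $k$. Two lemmas are needed. The first one guarantees that the boundary divisors we meet are big, and the second one is the Diophantine step.

\begin{lem}\label{lem:divisor}
Assume that $\dim|L|\geq 1$ and that $H^0(V,K_V+jH)\neq0$ for some $j$ with $0<j<d$. Then $\Delta$ contains a hypersurface of $|L|$.
\end{lem}

\begin{proof}
Otherwise some line of $|L|$ avoids $\Delta$. Its preimage in $B^\circ$ is $\CC^2\setminus\{0\}$, which is simply connected, so $\Fc$ is constant on it. For a nonzero $\omega\in H^0(V,K_V+jH)$, the map $f\mapsto[\omega]_f$ is then a holomorphic vector-valued function on $\CC^2\setminus\{0\}$. It does not vanish, by \eqref{eq:smoothF}, and it satisfies $[\omega]_{\lambda^df}=\lambda^{-j}[\omega]_f$ for real $\lambda>0$. So it is unbounded near the origin, contrary to Hartogs' theorem.
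\end{proof}

\begin{lem}\label{lem:dioph}
Let $\overline Z$ be a smooth projective geometrically connected variety of dimension $m\geq1$ over $k$. Let $D$ be a big simple normal crossing divisor which splits indefinitely over $\CC$. Then no set of $(D,S)$-integral points is Zariski dense in $\overline Z$.
\end{lem}

\begin{proof}
We are free to enlarge $k$ and $S$, so we assume that the components $D_i$ are geometrically irreducible. Choose a very ample divisor $A$ such that every $A+D_i$ is very ample. Since $D$ is big, there is an integer $a\geq 1$ such that $aD-A$ is linearly equivalent to an effective divisor. Set $b=6a$ and choose an integer
\begin{equation}\label{eq:q}
q>2mb(b+1)^{m-1}\max_i\frac{A^{m-1}\cdot D_i}{A^m}.
\end{equation}
Let $\pi:\overline Z{}'\to\overline Z$ be a cover as in the definition, with at least $q$ components above each $D_i$. It descends to a number field, so we may assume that it is defined over $k$, together with these components. Set $\delta=\deg\pi$ and $\Ac=\pi^*A$.

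Locally in the analytic topology, $\overline Z{}'$ is the quotient of a polydisc by a finite abelian group, and the polydisc maps to $\overline Z$ by taking powers of the coordinates. Hence $\overline Z{}'$ is Cohen--Macaulay, $\pi$ is flat, and $\pi^{-1}(D_i)$ is locally irreducible. We can therefore write $\pi^*D_i=\sum_lE_{il}$, where the $E_{il}$ are effective Cartier divisors with disjoint irreducible supports. The local equations of $E_{il}$ are pulled back from those of $D_i$, so the whole family $(E_{il})$ intersects properly. For each $i$, the Galois group permutes the $E_{il}$ transitively. Thus, for $E=E_{il}$,
\begin{equation}\label{eq:degE}
\Ac^{m-1}\cdot E\leq\frac{\delta}{q}\,A^{m-1}\cdot D_i.
\end{equation}

We have $\Oc(-E)|_E=\pi^*\Oc(-D_i)|_E$. Sections of $A+D_i$ and of $A$ which do not vanish on $D_i$ give injections of $\Oc(-D_i)|_{D_i}$ and of $\Oc_{D_i}$ into $\Oc(A)|_{D_i}$. They remain injective after the flat pullback to $E$. Hence
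$$h^0\big(E,(N\Ac-sE)|_E\big)\leq h^0\big(E,(b+1)N\Ac|_E\big)\qquad\text{for } 0\leq s\leq bN.$$
Subtracting $E$ one copy at a time and using \eqref{eq:degE}, we get for these values of $s$
\begin{align*}
h^0(N\Ac-sE)&\geq h^0(N\Ac)-bN\,h^0\big(E,(b+1)N\Ac|_E\big)\\
&\geq\frac{\delta N^m}{m!}\Big(A^m-\frac{mb(b+1)^{m-1}}{q}\,A^{m-1}\cdot D_i\Big)+o(N^m).
\end{align*}
By \eqref{eq:q}, this is at least $h^0(N\Ac)/2$ when $N$ is large. Therefore $\beta(\Ac,E)\geq b/2$.

By the Chevalley--Weil theorem, we may assume that each of the given integral points $P$ lifts to a $k$-point $P'$ of $\overline Z{}'$. We apply \eqref{eq:RV} with $\varepsilon=1/b$. For $P$ outside a proper Zariski closed subset, we obtain
$$h_A(P)\leq a\,h_D(P)+O(1)=a\,m_S(P',\pi^*D)+O(1)\leq\frac{3a}{b}\,h_{\Ac}(P')+O(1)=\frac12h_A(P)+O(1).$$
These points have bounded height, so there are finitely many of them.
\end{proof}

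Combining these lemmas with Section \ref{sec:monodromy} gives a general criterion.

\begin{prop}\label{prop:criterion}
Assume that $H^0(V,K_V+jH)\neq0$ for some $j$ with $0<j<d$. Let $\Theta\subset|dH|$ be a closed subvariety such that every singular member of $\Theta(\CC)$ has a witness. Then, for every $S$, only finitely many members of $\Theta(k)$ have good reduction outside $S$.
\end{prop}

\begin{proof}
After enlarging $S$, the ring $\Oc_{k,S}$ is principal and the model $\Vc$ of $V$ is smooth with geometrically connected fibers. We may also assume that $L$ extends to $\Vc$, and that its module of sections is free and commutes with base change. The singular members then form a closed subset $\Dc$ of a projective space over $\Oc_{k,S}$, with generic fiber $\Delta$. The closure in $\Vc$ of a hypersurface $X$ is the zero scheme of a primitive section. So, if $X$ has good reduction, it defines an $\Oc_{k,S}$-point of the complement of $\Dc$.

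Suppose that $\Theta(k)$ contains infinitely many such points. Let $Z_0$ be an irreducible component of positive dimension of their Zariski closure. It is not contained in $\Delta$, and it is geometrically irreducible because its $k$-points are dense. Choose a projective resolution $g:\overline Z\to Z_0$ such that $g^{-1}(\Delta)$ is the support of a simple normal crossing divisor $D$. By Lemma \ref{lem:divisor}, this support contains the pullback of a hypersurface of $|L|$. As $g$ is birational onto $Z_0$, the divisor $D$ is big. It splits indefinitely by Proposition \ref{prop:split}.

Our points in the open subset of $Z_0$ over which $g$ is an isomorphism lift to a Zariski dense subset of $\overline Z(k)$. Enlarge $S$ so that $g$ extends to a projective model of $\overline Z$. The closure of $D$ in this model maps into $\Dc$, so the lifts are $(D,S)$-integral. This contradicts Lemma \ref{lem:dioph}.
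\end{proof}

It remains to produce witnesses.

\begin{thm}\label{thm:main}
Let $V$ be a smooth projective geometrically connected variety over a number field $k$, and let $H$ be an ample line bundle on $V$. Assume that there is an integer $j$ such that
$$0\leq j\leq\alpha(V,H)\qquad\text{and}\qquad H^0(V,K_V+jH)\neq0.$$
Then there is an integer $d_0$, depending only on the complex pair $(V,H)$, with the following property. For every $d>d_0$ and every finite set $S$, only finitely many hypersurfaces in $|dH|$ defined over $k$ have good reduction outside $S$.

More precisely, let $\nu$ be the maximal order of vanishing, at the points of $V$, of a nonzero section $\omega_0$ of $K_V+jH$. Let $j_1\geq1$ be such that $K_V+j_1H$ is globally generated. Then one can take $d_0=\max\{j,\,j_1(\nu+1)\}$.
\end{thm}

\begin{proof}
Let $d>d_0$. We have $0<j_1<d$, so by Proposition \ref{prop:criterion} it is enough to find a witness for every singular $X\in|dH|(\CC)$.

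Suppose that $X$ has a point $x$ of multiplicity at least $\nu+2$. The Tjurina ideal at $x$ is contained in $\mathfrak m_x^{\nu+1}$, so it does not contain $\omega_0$. Moreover $j/d\leq\alpha(V,H)/d\leq\lct(X)$. Hence $\omega_0$ is a witness.

Otherwise all the multiplicities of $X$ are at most $\nu+1$, and $\lct(X)\geq1/(\nu+1)>j_1/d$. Any section of $K_V+j_1H$ which does not vanish at a chosen singular point of $X$ is then a witness.
\end{proof}

We now draw the consequences announced in Section \ref{sec:intro}. For $j=0$ the condition on the $\alpha$-invariant is empty, and the hypothesis depends only on the birational class of $V$.

\begin{cor}\label{cor:genus}
Assume that $H^0(V,K_V)\neq0$. For all large $d$ and all $S$, only finitely many members of $|dH|(k)$ have good reduction outside $S$. If $H$ is very ample, this holds as soon as
$$d>(n+1)\,(K_V\cdot H^{n-1}+1).$$
\end{cor}

\begin{proof}
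Apply Theorem \ref{thm:main} with $j=0$. Let $H$ be very ample. Then $K_V+(n+1)H$ is globally generated, by Kodaira vanishing and Castelnuovo--Mumford regularity. The multiplicity of a canonical divisor at a point is at most its degree $K_V\cdot H^{n-1}$.
\end{proof}

The first assertion also holds if $V$ only has a finite \'etale cover of positive geometric genus. Indeed, after enlarging $k$ and $S$, the pullback of hypersurfaces to this cover is injective and preserves good reduction.

The corollary can also be read as a statement on one Diophantine equation. For $H$ very ample and $d$ as above, $\Delta$ is the zero set of an irreducible form $\Disc$ on $H^0(V,dH)$. Fix a basis of this space. Then for every $a\in k^*$ the equation
$$\Disc(f)=a$$
has finitely many solutions with $S$-integral coordinates. Indeed, once $S$ is large enough each solution defines a hypersurface with good reduction, and this hypersurface determines $f$ up to a root of unity.

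For Fano varieties we take $j=1$, and no assumption on the size of $d$ is needed.

\begin{cor}\label{cor:fano}
Let $V$ be a smooth Fano variety over $k$ with $\alpha(V,-K_V)\geq1$. For every $d\geq2$ and every $S$, only finitely many members of $|-dK_V|(k)$ have good reduction outside $S$.
\end{cor}

\begin{proof}
Take $H=-K_V$ and $j=1$. The constant section $1$ of $K_V+H=\Oc_V$ vanishes nowhere, and $\lct(X)\geq1/d$ for all $X\in|dH|$. So this section is a witness for every singular member, and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{ex}
By \cite{Puk05}, the hypersurfaces $V=\{G=0\}\subset\PP^{n+1}$ of degree $n+1\geq6$ satisfy $\alpha(V,-K_V)=1$ for all $G$ in a nonempty Zariski open set. Fix such a form $G$ with coefficients in $k$. For each $d\geq2$ and each $S$, there are only finitely many complete intersections
$$\{G=F=0\}\subset\PP^{n+1}_k,\qquad\deg F=d,$$
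with good reduction outside $S$. No condition is imposed on the hypersurface $\{F=0\}$ itself. By \cite{Puk17}, the corollary also applies to a general Fano complete intersection of index one, codimension $l$ and dimension $n\geq2l+3$, provided that one of its equations has degree at least $8$.
\end{ex}

Finally, the second case in the proof of Theorem \ref{thm:main} requires nothing of $V$.

\begin{cor}\label{cor:subsystem}
Let $V$ be arbitrary, let $H$ be very ample, let $d>n+1$, and set $e=\lfloor d/(n+1)\rfloor$. Let $\Theta\subset|dH|$ be a closed subvariety whose members have multiplicity at most $e$ at every point. Then, for every $S$, only finitely many members of $\Theta(k)$ have good reduction outside $S$. This applies to a general linear subsystem of dimension less than $\binom{e+n}{n}-n$.
\end{cor}

\begin{proof}
The members of $\Theta$ satisfy $\lct\geq1/e\geq(n+1)/d$, and $K_V+(n+1)H$ is globally generated. So every singular member has a witness, and Proposition \ref{prop:criterion} applies. Since $dH$ separates $e$-jets, the hypersurfaces with a point of multiplicity greater than $e$ form a closed subset of codimension at least $\binom{e+n}{n}-n$. A general linear subsystem of smaller dimension avoids it.
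\end{proof}

For $V=\PP^n$ and $H=\Oc(1)$, the $\alpha$-invariant is $1$, whereas $K_V+jH$ has sections only for $j\geq n+1$. The hypersurfaces with $\lct<(n+1)/d$ therefore have no witness. Our argument gives no information along boundary divisors which consist of such hypersurfaces, and this is why it does not reach the complete linear systems on $\PP^n$.

\end{document}
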